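\documentclass[11pt]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\underline m}
\newcommand{\um}{\overline m}
\newcommand{\lr}{\underline\rho}
\newcommand{\ur}{\overline\rho}
\newcommand{\lu}{\underline u}
\newcommand{\uZ}{\overline Z}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfD}{\mathsf D}
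\newcommand{\sfB}{\mathsf B}
\newcommand{\sfN}{\mathsf N}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfR}{\mathsf R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Ostwald ripening in the condensing zero-range process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Lifshitz--Slyozov--Wagner equation from a stochastic lattice gas. The lattice gas is the symmetric zero-range process on $\Z^d$, $d\ge3$, with jump rates $1+bk^{-\sigma}$, for any $b>0$ and $0<\sigma<1$. We start from a critical fluid containing independently placed condensates of size of order $L$, at number density $1/L$. We prove that on the time scale $L^{1+\sigma}$ their size distribution follows the mean-field equation, and that no macroscopic mass goes into new condensates. The result holds for all macroscopic times, through the continual extinction of condensates. It is uniform in the volume, and therefore includes the infinite lattice.

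The lattice enters the limit through one number, the capacity of a site. This reflects a principle formulated by Peletier and Schlichting for cosh gradient systems: a fast network between two terminals acts as a single edge, with the capacity as its conductance. We use this reduction to build a moving convex tube of configurations, and we show that the $H^{-1}$-distance of the process to the tube remains negligible.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\bigskip
\noindent\textbf{Notation.}
\begin{center}\small
\begin{tabular}{lll}
$g$, $v$ & jump rate, $g(k)=1+v(k)$ for $k\ge1$ & \eqref{eq:g}\\
$\nu$, $\rho_c$ & critical one-site law and critical density & Sec.~\ref{ss:model}\\
$L$, $N$ & size of the condensates, side of the torus & Sec.~\ref{ss:model}\\
$\kappa$, $\kappa_r$, $h_r$ & capacities and equilibrium potential of a site & \eqref{eq:kappa}, \eqref{eq:hr}\\
$a$, $X$, $f_\tau$ & mean field, characteristics, size distribution & Def.~\ref{def:LSW}\\
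$\lm$, $\um$, $w$, $\eps$ & barriers around the characteristics & Sec.~\ref{ss:barriers}\\
$S$, $S^\circ$ & initial condensates, isolated ones & Sec.~\ref{ss:reduction}\\
$\sfP$, $\sfR$ & reduced potential and its residual & \eqref{eq:PR}\\
$\sfT$, $\sfD$, $\sfB$, $\sfN$ & terminal, dropped, bad and near-contact sites & Sec.~\ref{ss:tube}\\
$\Psi$, $Z$, $\mu$ & half the squared distance to the tube, minimizer, residual & \eqref{eq:Psi}
\end{tabular}
\end{center}

\section{Introduction}

\emph{Ostwald ripening} is the growth of large droplets of a dense phase at the expense of small ones. In the theory of Lifshitz, Slyozov and Wagner (LSW) \cite{LS61,Wag61}, droplets communicate only through a spatially constant mean field $a(\tau)$. In the version that concerns us, the density $f_\tau(m)$ of droplets of mass $m>0$ solves
\begin{equation}\label{eq:LSW}
\partial_\tau f+\kappa\,\partial_m\bigl[(a(\tau)-bm^{-\sigma})f\bigr]=0,
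\qquad \int_0^\infty mf_\tau(m)\dd m=\text{constant}.
\end{equation}
The constraint determines $a$.

Equations of this type have been derived from deterministic models. For a stochastic particle system on a lattice there are further obstacles: the dilute phase fluctuates, and it is supersaturated, so that new droplets may nucleate. Even for the condensing zero-range process, one of the simplest such systems, the mean-field description of coarsening in dimension $d\ge3$ has rested on heuristics and simulations \cite{God03,GSS03,EH05}.

In this paper we prove that description, with the exact value of $\kappa$, for the zero-range processes whose critical measure has stretched-exponential tails. To our knowledge this is the first derivation of an LSW equation from a stochastic lattice gas in finite dimension.

\paragraph{Outline.}
The rest of this section is an overview: it presents the model, a formal derivation of \eqref{eq:LSW}, the main theorem, the method, and earlier work. Sections~\ref{s:LSW}--\ref{s:fluid} supply three ingredients, namely barriers for \eqref{eq:LSW}, the reduction of the lattice to capacities, and an estimate on the fluid. Section~\ref{s:tube} combines them. Two proofs that concern only \eqref{eq:LSW} are in Appendix~\ref{app}.

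\subsection{The condensing zero-range process}\label{ss:model}

Fix $d\ge3$, $b>0$ and $\sigma\in(0,1)$, and set
\begin{equation}\label{eq:g}
v(m):=bm^{-\sigma}\quad(m>0),\qquad g(0):=0,\qquad g(k):=1+v(k)\quad(k\ge1).
\end{equation}
The sites form the torus $(\Z/N\Z)^d$, or $\Z^d$ if $N=\infty$. Write $\one_x$ for the indicator of the site $x$. The process $\eta(t)$ has occupation numbers $\eta_x\in\N_0$ and generator
\[
\mathcal AF(\eta):=\sum_x\sum_{y\sim x}g(\eta_x)\bigl[F(\eta-\one_x+\one_y)-F(\eta)\bigr].
\]
It is reversible for the product measures with marginals $\nu_\varphi(k)\propto\varphi^k/(g(1)\cdots g(k))$. These exist exactly for fugacities $\varphi\in[0,1]$. The critical marginal $\nu:=\nu_1$ satisfies $\nu(k)\le\exp(-ck^{1-\sigma})$. Its mean $\rho_c$ is therefore finite, and it bounds the mean of every $\nu_\varphi$. Mass in excess of $\rho_c$ collects on a sparse set of highly occupied sites, the \emph{condensates} \cite{Eva00,GSS03}.

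We start the process after the condensates have formed.

\begin{assumption}[Initial data]\label{ass}
Let $f_0$ be a probability density on a bounded interval $(0,m_*]$ with $f_0(m)\le C_0m^\sigma$, and set $M:=\int mf_0\dd m$. For $L\ge2$ we take
\[
\eta_x(0):=\xi_x+\lfloor Lm_x\rfloor,
\]
where all $\xi_x$ and $m_x$ are independent, $\xi_x$ has law $\nu$, and $m_x$ has law $(1-L^{-1})\delta_0+L^{-1}f_0(m)\dd m$.
\end{assumption}

The total density is $\rho_c+M+O(1/L)$, so each phase carries a positive fraction of the mass. The bound $f\le C_0m^\sigma$ is natural for \eqref{eq:LSW}, which preserves it (Lemma~\ref{l:char}).

\subsection{The fluid as a two-terminal network}\label{ss:formal}

This subsection is formal and is not used in the proofs.

Peletier and Schlichting \cite{PS23} study gradient systems built from $\mathsf C^*(s)=4(\cosh(s/2)-1)$. An edge of conductance $k$ between nodes with relative densities $p$ and $q$ then carries the flux
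\[
k\sqrt{pq}\;(\mathsf C^*)'(\log p-\log q)=k(p-q).
\]
They show in \cite[Sec.~7]{PS23} that a finite network of such edges, whose interior nodes are fast and store no mass, reduces to a single edge of the same type between its two terminals. The conductance of that edge is the capacity of the network.

Now take a condensate as one terminal and the distant fluid as the other. The fluid relaxes quickly and its density is pinned near $\rho_c$, so it stores no \emph{additional} mass. The role of the relative density is played by the mean jump rate. This is $g(Lm)=1+L^{-\sigma}v(m)$ at a condensate of size $Lm$, and we write it as $1+L^{-\sigma}a$ far away. The conductance should be
\begin{equation}\label{eq:kappa}
\kappa:=\inf\Bigl\{\sum_{\{x,y\}:\,x\sim y}(h_x-h_y)^2:\ h:\Z^d\to\mathbb R\text{ finitely supported},\ h_0=1\Bigr\},
\end{equation}
which is $2d$ times the escape probability of simple random walk. The condensate thus gains particles at rate $\kappa L^{-\sigma}(a-v(m))$. On the time scale $t=L^{1+\sigma}\tau$ this is \eqref{eq:LSW}.

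\subsection{Main result and discussion}

\begin{definition}[Solutions of the LSW equation]\label{def:LSW}
For bounded measurable $a:[0,T]\to[0,\infty)$, the \emph{characteristic} $X(\cdot,m)$ solves
\[
\dot X=\kappa\bigl(a(\tau)-v(X)\bigr),\qquad X(0,m)=m,
\]
until it reaches $0$, and equals $0$ afterwards. We set $X(\cdot,0):=0$. Let $f_\tau$ be the push-forward of $f_0$ under $X(\tau,\cdot)$, restricted to $(0,\infty)$. We call $(a,X)$ a \emph{solution} of \eqref{eq:LSW} if $\int X(\tau,m)f_0(m)\dd m=M$ for all $\tau\in[0,T]$.
\end{definition}

We write $\eta^\tau:=\eta(L^{1+\sigma}\tau)$.

\begin{theorem}[LSW limit]\label{t:main}
Let Assumption~\ref{ass} hold and let $T>0$. Equation \eqref{eq:LSW}, with $\kappa$ given by \eqref{eq:kappa}, has a unique solution on $[0,T]$. As $L\to\infty$, uniformly in $L\le N\le\infty$ and $\tau\in[0,T]$:
\begin{enumerate}
\item The condensates follow the characteristics,
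\[
\E\Bigl[\,\bigl|L^{-1}\eta^\tau_0-X(\tau,m_0)\bigr|\ \Big|\ m_0>0\Bigr]\longrightarrow0.
\]
\item The other sites remain critical and carry no condensed mass,
\[
\sum_{k\ge0}(1+k)\,\bigl|\PP(\eta^\tau_0=k\mid m_0=0)-\nu(k)\bigr|\longrightarrow0.
\]
\end{enumerate}
In particular, $L\,\E\,\phi(\eta_0^\tau/L)\to\int\phi f_\tau\dd m$ for every Lipschitz function $\phi$ that vanishes near $0$.
\end{theorem}

\begin{example}[The growth law and its constant]
Set $y_*:=(1+\sigma)^{1/\sigma}$, $\theta:=\sigma y_*^{-1-\sigma}$ and $V(y):=\theta y+y^{-\sigma}-1$. Then $V>0$ on $(0,y_*)$, with a double zero at $y_*$. The LSW profile
\[
f_0(y)\propto\frac1{V(y)}\exp\Bigl(-\theta\int_0^y\frac{\dd y'}{V(y')}\Bigr),\qquad 0<y<y_*,
\]
satisfies Assumption~\ref{ass} and $(Vf_0)'=-\theta f_0$. Substitution in \eqref{eq:LSW} gives $f_\tau(m)=\Lambda^{-2}f_0(m/\Lambda)$ and $a=b\Lambda^{-\sigma}$, where $\Lambda^\sigma\dot\Lambda=\kappa b\theta$ and $\Lambda(0)=1$. By Theorem~\ref{t:main} the particle system started from this profile coarsens self-similarly, for times $t=O(L^{1+\sigma})$, with characteristic size
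\[
L\Lambda=\bigl(L^{1+\sigma}+\sigma(1+\sigma)^{-1/\sigma}\kappa b\,t\bigr)^{1/(1+\sigma)}.
\]
For $d=3$ we have $\kappa\approx3.957$.
\end{example}

\begin{remark}[What is not covered]
Theorem~\ref{t:main} concerns the ripening stage. It does not describe how the first condensates emerge from a homogeneous state. Nor does it address the selection of a profile as $\tau\to\infty$, which is delicate already for LSW equations themselves \cite{NP99}. For $\sigma=1$ the noise should survive in the limit, and for $d\le2$ the capacity vanishes; our proof does not apply in these cases.
\end{remark}

\subsection{Comparison with a tube}

The formal argument leaves three difficulties open. First, $v$ is decreasing and unbounded. The process is therefore not attractive, and an $H^{-1}$ comparison with one reference solution breaks down at every vanishing condensate. Secondly, the initial entropy per condensate is of the same order as the nucleation barrier, so an entropy bound alone does not exclude new condensates. Thirdly, in infinite volume every bad local event occurs somewhere, which rules out a pathwise maximum principle.

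We deal with all three by comparing the process with a convex \emph{set} of configurations, the tube. It consists of the configurations $L\lm+\lr+\Delta Z$. Here $\lm$ is a perturbation of the LSW solution, $\lr$ is a constant slightly above $\rho_c$, and the potential $Z$ is non-negative and is small at the large condensates. The tube allows small piles of particles anywhere.

The tube is designed so that the drift of the process points inward on its boundary. The squared distance to it then obeys a Gronwall inequality whose source vanishes as $L\to\infty$, \emph{for a tube of fixed width}. It is therefore harmless that the Gronwall constant blows up as the tube becomes thin. The noise increases the distance only through sites where a constraint is almost active, and we show that these sites are very rare.

\subsection{Bibliographic comments}

\emph{Coarsening of the zero-range process.}
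The rates \eqref{eq:g} belong to the family of Evans \cite{Eva00}. Scaling theories of coarsening are due to Godr\`eche \cite{God03} and to Gro{\ss}kinsky, Sch\"utz and Spohn \cite{GSS03}; see the review \cite{EH05}. The closest rigorous results are of two kinds. Beltr\'an, Jara and Landim \cite{BJL17} and Beltr\'an, Choi and Landim \cite{BCL26} obtain diffusion limits for the condensate sizes when $\sigma=1$ and the number of sites is fixed. Grosskinsky and Jatuviriyapornchai \cite{GJ19} derive mean-field equations on the complete graph, for times of order one. In Theorem~\ref{t:main} the interaction is local, the number of condensates is infinite, and the time scale diverges. On the torus, the hydrodynamic limit for subcritical profiles is proved in \cite{Sta15}, and a Young-measure description of general profiles in \cite{LS19}; neither tracks condensate sizes.

\medskip
\emph{Derivations of LSW equations.}
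Niethammer \cite{Nie99} derived the LSW theory from a Stefan problem, and Niethammer and Otto \cite{NO01} treated systems as large as the screening length. The passage from the Becker--D\"oring equations, which are already of mean-field type, is due to Penrose \cite{Pen97} and Niethammer \cite{Nie03}; Schlichting \cite{Sch19} gave a gradient-flow proof. All these start from deterministic equations. In the classical theory the conductance grows with the droplet radius. Here it is constant, because a condensate occupies one site. The use of characteristics for well-posedness follows Niethammer and Pego \cite{NP00}.

\medskip
\emph{Tools.}
The reduction to a capacity is the idea that we take from \cite{PS23}. The theorem there concerns finite linear networks, so we prove the version that we need. It is also related to the correctors of Cioranescu and Murat \cite{CM82}. The $H^{-1}$ method for particle systems goes back to Chang and Yau \cite{CY92}; see also \cite{GQ00,Jar09}. The use of entropy dissipation follows Guo, Papanicolaou and Varadhan \cite{GPV88}, and the comparison with birth--death chains is a form of Stein's method \cite{BX01}.

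\section{The LSW equation}\label{s:LSW}

Constants $c,C>0$ may depend on $d,b,\sigma,f_0,T$ and on a bound for $a$.

\subsection{Characteristics}

\begin{lemma}\label{l:char}
Let $0\le a\le a_*$ with $a_*>0$, and define $x_*$ by $v(x_*)=2a_*$. A characteristic that is in $(0,x_*]$ decreases until it vanishes. For $m\le m_*$ and $s\le\tau$ with $X(\tau,m)>0$, the quantity $J(s,\tau):=\exp\bigl(\kappa\int_s^\tau|v'(X)|\bigr)$ satisfies
\begin{equation}\label{eq:J}
\Bigl(\frac{X(s,m)}{X(\tau,m)}\Bigr)^\sigma\le J(s,\tau)\le C\Bigl(\frac{X(s,m)}{X(\tau,m)}\Bigr)^\sigma.
\end{equation}
Moreover $f_\tau$ has a density, and $f_\tau(m)\le C_0m^\sigma$.
\end{lemma}

\begin{proof}
On $(0,x_*]$ we have $\dot X\le-\kappa v(X)/2$. Hence the integral of $1/X$ over the lifetime within $[0,T]$ is at most $T/x_*+\int_0^{x_*}2(\kappa xv(x))^{-1}\dd x<\infty$. Integrating the identity $\kappa|v'(X)|=\sigma(\kappa a-\dot X)/X$ gives \eqref{eq:J}. Since $\partial_mX(\tau,m)=J(0,\tau)$, we get $f_\tau(X)=f_0(m)/J(0,\tau)\le C_0X^\sigma$.
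\end{proof}

\begin{prop}[Existence]\label{p:exist}
Equation \eqref{eq:LSW} has a solution on $[0,T]$.
\end{prop}

The proof is in Appendix~\ref{app:exist}. From now on we fix an arbitrary solution $(a,X)$, with $a_*$ and $x_*$ as above. Uniqueness will follow from the convergence.

\subsection{Barriers}\label{ss:barriers}

We use one numerical fact:
\begin{equation}\label{eq:Polya}
2d\le1.54\,\kappa\qquad\text{for all }d\ge3.
\end{equation}
Indeed, $2d/\kappa$ is the expected number of visits of simple random walk to its starting point. For $d=3$ it equals $1.5163\ldots$ \cite{Wat39}. In general it equals $\int_0^\infty(\E\,\ee^{-t(1-\cos U)/d})^d\dd t$ with $U$ uniform on $[0,2\pi]$, which decreases in $d$ by H\"older's inequality.

Let $\lambda>0$ and $0<\delta\le x_*/3$. For $m\le m_*$ define $\eps(\tau)$ and, as long as $X>0$, $z(\tau,m)$ by
\[
\eps(\tau):=\delta^{3(1+\sigma)/2}\ee^{\lambda\tau},\qquad
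\dot z=\kappa|v'(X)|\,(2z+30\eps),\qquad z(0,m)=0.
\]
We call the label $m$ \emph{large} at time $\tau$ if $X(\tau,m)>\delta$, and \emph{small} otherwise. A small label stays small. For large labels set
\[
\lm:=X+\kappa\bigl(\tfrac1{10}z-\eps\bigr),\qquad \um:=X+\kappa(\eps-z).
\]
For small labels set $\um:=0$, and let $\lm$ decrease at speed $\frac\kappa2v(3\delta)$ until it reaches $0$, where it stays. This decrease starts from the last value that $\lm$ had as a large label, or from $m$ if $m\le\delta$. Thus $\lm$ is Lipschitz in $\tau$, uniformly in $m$. Finally set
\[
w:=2\eps+\frac{\lm-\um}\kappa,\qquad \beta:=a-\dot\eps-\frac{\dot\lm}\kappa.
\]
For large labels, $w=\frac{11}{10}z$ and $\beta=v(X)-\frac1{10}\dot z$.

\begin{prop}[Barriers]\label{p:barrier}
There is a $\lambda$ such that the following holds for all sufficiently small $\delta$ and all $\tau\in[0,T]$.
\begin{enumerate}
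\item We have $\eps\le C\delta^{(3-\sigma)/2}$, and $z\le C\delta^{(3-\sigma)/2}$ for large labels, with $C$ independent of $\delta$. Also $\lm\ge0$ and $w\ge0$, and $\lm\le1.1\,\delta$ for small labels.
\item There is an $\alpha=\alpha(\delta)>0$ with $\int\lm f_0\dd m\le M-2\alpha$ and $\int\um f_0\dd m\ge M+2\alpha$.
\item For large labels,
\begin{equation}\label{eq:inward}
\lm-2dw\ge X-\frac\delta{10},\qquad
v(\lm-2dw)\le\beta+\dot w,\qquad
v\bigl(X+\kappa(\tfrac15z+3\eps)\bigr)\ge\beta.
\end{equation}
\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app:barrier}. Note that $(3-\sigma)/2>1$, so that $\eps$ and $z$ are much smaller than $\delta$.

\section{Reduction of the lattice to capacities}\label{s:cap}

Until the last step of the proof we assume $L\le N<\infty$. The symbol $o(\cdot)$ refers to $L\to\infty$ and is uniform in $N$ and $\tau$. We use three scales, each of the order of a power of $\log L$:
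\begin{equation}\label{eq:scales}
K_1:=\lceil(\log L)^{2/(1-\sigma)}\rceil,\qquad r:=K_1^2,\qquad K_2:=\lceil r^{2d/(1-\sigma)}\rceil.
\end{equation}

\subsection{Potential theory}

For functions on the torus, $\ip\cdot\cdot$ and $\|\cdot\|$ are the unnormalized $\ell^2$ product and norm, and $\av$ is the spatial average. We set $\Delta h_x:=\sum_{y\sim x}(h_y-h_x)$ and $\|\nabla h\|^2:=\ip h{-\Delta h}\le4d\|h\|^2$.

Let $G$ equal $(-\Delta)^{-1}$ on functions of mean zero and $0$ on constants, and set $\|h\|_{-1}^2:=\ip h{Gh}$. This seminorm ignores constants. The kernel of $G$ satisfies $|G(x)|\le G(0)$. By its Fourier representation, $G(0)\to1/\kappa$ as $N\to\infty$. In particular $G(0)\le1/2$ for large $L$.

For an integer $R\ge1$ let $B_R:=\{|x|_\infty<R\}$. Let $h_R$ be $1$ at the origin, $0$ outside $B_R$, and harmonic elsewhere. Then $0\le h_R\le1$ and
\begin{equation}\label{eq:hr}
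-\Delta h_R=\kappa_R(\one_0-\omega_R),
\end{equation}
where $\omega_R$ is a probability measure on $\{|x|_\infty=R\}$ and $2d\ge\kappa_R\downarrow\kappa$. Testing \eqref{eq:hr} with $|x|^2$, and with $h_r$ for $r\ge R$, gives
\begin{equation}\label{eq:series}
\sum_xh_R(x)\ge\frac{\kappa R^2}{2d},\qquad \kappa_R\ip{\omega_R}{h_r}=\kappa_R-\kappa_r.
\end{equation}

\subsection{One edge per condensate}\label{ss:reduction}

Let $S:=\{x:m_x>0\}$. Let $S^\circ$ consist of those $x\in S$ with no other point of $S$ within $|\cdot|_\infty$-distance $4r$. Then
\begin{equation}\label{eq:noniso}
\E|S\setminus S^\circ|\le Cr^dL^{-2}N^d.
\end{equation}
A function $s(m)$ with $s(0)=0$ defines a lattice function $s_x:=s(m_x)$. We set
\begin{equation}\label{eq:PR}
\sfP s:=\frac1\kappa\sum_{x\in S^\circ}s_x\,h_r(\cdot-x),\qquad \sfR s:=s-\av(s)+\Delta\sfP s.
\end{equation}
The terms of $\sfP s$ have disjoint supports, and $(\sfP s)_x=s_x/\kappa$ on $S^\circ$. The next lemma says that $\sfP s$ is the potential of the sources $s$, up to negligible energy. In this sense each condensate is attached to a common node by an edge of conductance $\kappa$.

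\begin{lemma}[Reduction]\label{l:reduction}
For bounded measurable $s$ with $s(0)=0$, we have $\E\|\sfR s\|_{-1}^2\le\|s\|_\infty^2\,o(N^d/L)$.
\end{lemma}

\begin{proof}
Set $k:=\one_0+\kappa^{-1}\Delta h_r$ and $s':=s\one_{S\setminus S^\circ}$. Up to a constant, $\sfR s=k*s-\kappa^{-1}\Delta(h_r*s')$. The $s_x$ are i.i.d.\ with variance at most $\|s\|_\infty^2/L$, so $\E\|k*s\|_{-1}^2\le\|s\|_\infty^2\|k\|_{-1}^2N^d/L$. By \eqref{eq:hr},
\[
\|k\|_{-1}^2=G(0)-\frac2\kappa\bigl(1-\av(h_r)\bigr)+\frac{\kappa_r}{\kappa^2}\longrightarrow0.
\]
For the other term, $\|\Delta(h_r*s')\|_{-1}^2=\|\nabla(h_r*s')\|^2\le Cr^{2d}\|s'\|^2$, and we use \eqref{eq:noniso}.
\end{proof}

\section{The fluid is rarely supersaturated}\label{s:fluid}

Let $P_t$ be the law of $\eta(t)$, which is translation invariant. Let $\bar P$ be its average over $0\le t\le TL^{1+\sigma}$, with expectation $\bar E$. Set $\pi:=h_r/\sum_xh_r(x)$. This section proves the following estimate.

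\begin{prop}\label{p:fluid}
For every $\alpha>0$, we have $\bar P\bigl(\ip\pi\eta\ge\rho_c+\alpha\bigr)=o(L^{-\sigma})$.
\end{prop}

The entropy per site is itself of order $L^{-\sigma}$. The gain therefore has to come from the dissipation.

\subsection{Entropy and dissipation}

Let $\mathcal H(P)$ be the relative entropy of $P$ with respect to the product measure with marginal $\nu$. Since $\nu(k)/\nu(k+j)\le g(1)\cdots g(j)$, the shift of $\nu$ by $j$ has relative entropy at most $Cj^{1-\sigma}$. By convexity, $\mathcal H(P_0)\le CL^{-\sigma}N^d$.

For a configuration $\zeta$ set $j_x^t(\zeta):=g(\zeta_x+1)P_t(\zeta+\one_x)$. The entropy production is the sum of $(j^t_x-j^t_y)\log(j^t_x/j^t_y)$ over $\zeta$ and over the edges. This is an identity for finite chains, applied at each total particle number. We have $(p-q)\log(p/q)\ge4(\sqrt p-\sqrt q)^2$; the right-hand side is the cosh dissipation $2\sqrt{pq}\,\mathsf C^*(\log(p/q))$. Hence
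\begin{equation}\label{eq:EDI}
\mathcal H(P_t)+4\int_0^t\sum_{\{x,y\}:\,x\sim y}\sum_\zeta\Bigl(\sqrt{j_x^s(\zeta)}-\sqrt{j_y^s(\zeta)}\Bigr)^2\dd s\le CL^{-\sigma}N^d.
\end{equation}

We draw two consequences. By superadditivity and translation invariance, the marginal of $P_t$ on a fixed box $B$ has relative entropy at most $C|B|L^{-\sigma}$. By Pinsker's inequality,
\begin{equation}\label{eq:local}
P_t|_B\longrightarrow\nu^{\otimes B}\quad\text{in total variation, uniformly in }t.
\end{equation}
Next, let $\bar j_x$ be defined from $\bar P$. By \eqref{eq:EDI}, translation invariance and Cauchy--Schwarz, $\sum_\zeta|\bar j_x-\bar j_y|\le CL^{-1/2-\sigma}$ for neighbours. Therefore, for all $x$ and $y$,
\begin{equation}\label{eq:move}
\sum_\zeta|\bar j_x(\zeta)-\bar j_y(\zeta)|\le C|x-y|\,L^{-1/2-\sigma}.
\end{equation}

Let $Q$ be a cube of side $\ell:=\lceil L^{2/5}\rceil$, disjoint from $B_r$ and within distance $C\ell$ of the origin. Let $\bar g\in[0,1+b]$ be the average of $g(\eta_y)$ over $y\in Q$. The sites of $B_r$ see $Q$ as a reservoir of fugacity $\bar g$, in the following sense.

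\begin{lemma}\label{l:Stein}
Let $F(\eta,\varphi)$ depend only on $\eta|_{B_r}$ and on $\varphi\in[0,1+b]$. For $x\in B_r$,
\[
\bigl|\bar E\bigl[\bar gF(\eta,\bar g)-g(\eta_x)F(\eta-\one_x,\bar g)\bigr]\bigr|\le\vartheta_L\bigl(\|F\|_\infty+\Lip_\varphi F\bigr),\qquad\vartheta_L:=CL^{-\sigma-1/10}.
\]
\end{lemma}

\begin{proof}
The expectation is the average over $y\in Q$ of
\[
\sum_\zeta\bigl[\bar j_y(\zeta)F(\zeta,\bar g(\zeta+\one_y))-\bar j_x(\zeta)F(\zeta,\bar g(\zeta))\bigr].
\]
By \eqref{eq:move} its modulus is at most $C\ell L^{-1/2-\sigma}\|F\|_\infty+C\ell^{-d}\Lip_\varphi F$, and $\ell^{-d}\le L^{-6/5}$.
\end{proof}

\subsection{Intermediate sizes are unstable}

At a given fugacity, a pile tends either to dissolve or to keep growing. The next lemma quantifies this.

\begin{lemma}\label{l:onesite}
Let $(\varphi,Y)$ be a random element of $[0,1+b]\times\N_0$. Assume that for all $j\ge0$ and all Lipschitz $\chi$ with values in $[0,1]$,
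\[
\bigl|E[\varphi\chi(\varphi);Y=j]-g(j+1)E[\chi(\varphi);Y=j+1]\bigr|\le\vartheta(1+\Lip\chi).
\]
Then for integers $1\le k\le K$,
\[
P(Y=k)\le C\ee^{-ck^{1-\sigma}}+K^{-1}P(Y\ge K)+CK^2\vartheta.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be $1$ below $g(k)$, $0$ above $g(k)+1/k$, and affine in between. Set $p_j:=E[\chi(\varphi);Y=j]$ and $q_j:=E[1-\chi(\varphi);Y=j]$. Recall that $g$ is decreasing and at least $1$ on the positive integers.

For $j<k$ we have $p_{j+1}\le(1+\frac1k)\frac{g(k)}{g(j+1)}p_j+2k\vartheta$. Iterating,
\[
p_k\le\ee\prod_{j=1}^k\frac{g(k)}{g(j)}+2\ee k^2\vartheta.
\]
The factors with $j\le k/2$ are at most $1-ck^{-\sigma}$, so the product is at most $C\ee^{-ck^{1-\sigma}}$.

For $j\ge k$ we have $q_{j+1}\ge q_j-2k\vartheta$. Hence $q_k\le q_j+4K^2\vartheta$ for $K\le j<2K$. Averaging over these $j$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:fluid}}

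\textbf{Step 1. Removing piles above $K_1$.}
We apply the entropy inequality to the one-site marginal of $\bar P$, with the function $cK_2^{1-\sigma}\one\{\eta_0\ge K_2\}$ and $c$ small. This gives
\[
\bar P(\eta_0\ge K_2)\le CK_2^{\sigma-1}\bigl(L^{-\sigma}+\ee^{-cK_2^{1-\sigma}}\bigr)\le Cr^{-2d}L^{-\sigma}.
\]
By Lemma~\ref{l:Stein}, the pair $(\bar g,\eta_0)$ satisfies the hypothesis of Lemma~\ref{l:onesite} with $\vartheta=\vartheta_L$. Take $K=K_2$ and sum over $K_1<k<K_2$. By \eqref{eq:scales} we obtain $\bar P(\eta_0>K_1)\le Cr^{-2d}L^{-\sigma}$. The probability that some site of $B_r$ exceeds $K_1$ is therefore $o(L^{-\sigma})$. It remains to bound $\bar EF_0$, where $F_0$ is the indicator of
\[
\sum_x\pi_x\,\eta_x\one\{\eta_x\le K_1\}\ge\rho_c+\alpha.
\]

\textbf{Step 2. One birth--death chain.}
Let $\mathcal B_\varphi$ generate the chain on $\N_0$ with birth rate $\varphi$ and death rate $g$. Set $\Theta:=K_2^3$, and consider the Markov kernel $U_\varphi:=(1-\Theta\mathcal B_\varphi)^{-1}$. We claim that
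\begin{equation}\label{eq:mean}
\limsup_{L\to\infty}\ \sup_{\varphi\in[0,1+b]}\ \sup_{k\ge0}\ \sum_{j\le K_1}j\,U_\varphi(k,j)\le\rho_c.
\end{equation}
Write $p_j:=U_\varphi(k,j)$. Applying $\Theta U_\varphi\mathcal B_\varphi=U_\varphi-1$ to the indicator of $(j,\infty)$ gives $|\varphi p_j-g(j+1)p_{j+1}|\le1/\Theta$. Lemma~\ref{l:onesite}, with deterministic $\varphi$, yields $p_j\le C\ee^{-cj^{1-\sigma}}+C/K_2$ for $1\le j\le K_1$.

Take any sequence of $(L,\varphi,k)$ with $L\to\infty$, and pass to a subsequence along which $\varphi$ and every $p_j$ converge. Since $K_1^2/K_2\to0$, the sum in \eqref{eq:mean} converges to the first moment of the limit of $p$. That limit is a sub-probability with $\varphi p_j=g(j+1)p_{j+1}$. So either it vanishes, or $\varphi\le1$ and it is at most $\nu_\varphi$. This proves \eqref{eq:mean}.

\medskip
\textbf{Step 3. Making the sites independent.}
List the sites of $B_r$ as $x_1,\dots,x_n$. Define $F_i(\cdot,\varphi)$ by applying $U_\varphi$ to $F_{i-1}(\cdot,\varphi)$ in the variable $\eta_{x_i}$. Then $0\le F_i\le1$. The resolvent identity gives $\|U_\varphi-U_{\varphi'}\|_{\infty\to\infty}\le2\Theta|\varphi-\varphi'|$, so $\Lip_\varphi F_i\le2\Theta i$.

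We have $F_i-F_{i-1}=\Theta\mathcal B_\varphi F_i$, with $\mathcal B_\varphi$ acting on $\eta_{x_i}$. Lemma~\ref{l:Stein}, applied to $F_i(\eta+\one_{x_i},\varphi)-F_i(\eta,\varphi)$, bounds the expectation of this difference at $\varphi=\bar g$. Summing over $i$,
\[
|\bar EF_0-\bar EF_n(\eta,\bar g)|\le C\Theta^2n^2\vartheta_L=o(L^{-\sigma}).
\]
Finally, $F_n(\eta,\varphi)$ is the expectation of $F_0$ under the product of the laws $U_\varphi(\eta_x,\cdot)$. By \eqref{eq:series}, $\sum_x\pi_x^2\le Cr^{-2}$. Hoeffding's inequality and \eqref{eq:mean} give, for large $L$,
\[
F_n\le\exp(-c\alpha^2r^2/K_1^2)=o(L^{-\sigma}).
\]
This completes the proof.\qed

\section{Stability of the tube}\label{s:tube}

We fix a small $\delta$ as in Proposition~\ref{p:barrier}. In this section the constants $C$ and the terms $o(\cdot)$ may also depend on $\delta$. We view $X,\lm,\um,w,z,\beta$ as lattice functions through the labels $m_x$, and call a site large or small according to its label.

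\subsection{Setting}\label{ss:tube}

\paragraph{Background densities.}
Set $\lr(\tau):=\av(\eta-L\lm)$ and $\ur(\tau):=\av(\eta-L\um)$. By conservation of mass, both are determined by the initial data. Their variances are at most $CL/N^d=o(1)$, and Proposition~\ref{p:barrier} gives
\[
\E\lr\ge\rho_c+2\alpha-1/L,\qquad\E\ur\le\rho_c-2\alpha.
\]
Let $\Omega$ be the event that $\av(\eta)\le\rho_c+M+1$ and that $\lr\ge\rho_c+\alpha$ on $[0,T]$. The Lipschitz constant of $\lr$ is at most $CL|S|/N^d$, and $L|S|/N^d\to1$ in probability. Chebyshev's inequality on a finite grid of times therefore gives $\PP(\Omega)\to1$. We work on $\Omega$ and write $\E_\Omega[\,\cdot\,]:=\E[\,\cdot\,\one_\Omega]$.

\paragraph{Terminals.}
A site $x\in S^\circ$ is \emph{dropped}, permanently, at the first time at which it is large and $\eta_x<\delta L/2$. Let $\sfD(\tau)$ be the set of dropped sites; $\sfD(0)$ is empty for large $L$. The \emph{terminals} $\sfT(\tau)$ are the large sites of $S^\circ\setminus\sfD(\tau)$. The \emph{bad} sites are $\sfB:=\sfD\cup(S\setminus S^\circ)$.

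\paragraph{Distance to the tube.}
We define
\begin{equation}\label{eq:Psi}
\Psi:=\min\Bigl\{\tfrac12\|\eta-L\lm-\Delta Z\|_{-1}^2:\ Z\ge0\text{ everywhere},\ Z\le Lw\text{ on }\sfT\Bigr\}.
\end{equation}
There is a unique minimizer $Z$ with $\min Z=0$. We set
\[
\eta^*:=L\lm+\lr+\Delta Z,\qquad\mu:=\eta-\eta^*,\qquad\sfN:=\{Z<1\}\cup\sfT.
\]
The residual $\mu$ has mean zero. Hence $\|\mu\|^2\le8d\Psi$, and for every function $h$,
\begin{equation}\label{eq:expand}
\tfrac12\|\mu-\Delta h\|_{-1}^2=\Psi+\ip\mu h+\tfrac12\|\nabla h\|^2.
\end{equation}
Taking $h$ to be a small multiple of $\one_y$ gives the optimality conditions
\begin{equation}\label{eq:KKT}
\mu_y>0\ \Longrightarrow\ Z_y=0,\qquad\qquad\mu_y<0\ \Longrightarrow\ y\in\sfT\text{ and }Z_y=Lw_y.
\end{equation}
In particular $\mu$ is supported in $\sfN$. The constraints on $Z$ and \eqref{eq:inward} give
\begin{equation}\label{eq:term}
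\eta^*\ge L(\lm-2dw)\ge L(X-\delta/10)\qquad\text{on }\sfT.
\end{equation}
At any other site, either $\eta^*_y=\eta_y$, or $Z_y=0$ and hence $\Delta Z_y\ge0$. Thus $\eta^*\ge0$ everywhere.

Our Lyapunov function also counts the dropped sites:
\[
\mathcal V:=\Psi+\frac{\delta^2L^2}{25d}\,|\sfD|.
\]

\begin{prop}[Stability]\label{p:stable}
We have $\sup_{\tau\le T}\E_\Omega\mathcal V(\tau)=o(LN^d)$.
\end{prop}

To see that this is the right scale, note that there are about $N^d/L$ condensates, and that an error of order $L$ in one of them costs $L^2$. The proof uses three lemmas.

\subsection{The noise acts only near contact}

\begin{lemma}\label{l:noise}
With $\tau$ and $\sfT$ held fixed, $\mathcal A\Psi\le-\ip\mu{g(\eta)-1}+C|\sfN|$. Moreover,
\begin{equation}\label{eq:N}
\int_0^T\E_\Omega|\sfN|\dd\tau=o(L^{-\sigma}N^d).
\end{equation}
\end{lemma}

\begin{proof}
Consider a jump $\iota=\one_y-\one_x$. Since $|G\iota|\le1$, the function $Z-\one_{\sfN^c}G\iota$ is admissible in \eqref{eq:Psi}. Its residual for the configuration $\eta+\iota$ is $\mu-\Delta(\one_\sfN G\iota)$. By \eqref{eq:expand},
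\[
\Psi(\eta+\iota)-\Psi(\eta)\le\ip\mu{G\iota}+2d\sum_{y'\in\sfN}(G\iota)_{y'}^2.
\]
Multiply by $g(\eta_x)$ and sum over the directed edges. The first term gives $\ip{g(\eta)}{\Delta G\mu}=-\ip\mu{g(\eta)-1}$. For the second we use $\sum_\iota(G\iota)_{y'}^2=2G(0)$.

For \eqref{eq:N}, the expected number of sites within distance $r$ of $S$ is at most $Cr^dN^d/L=o(L^{-\sigma}N^d)$. Let $y$ be any other site of $\sfN$. On $y+B_r$ we have $\lm=0$ and $\mu\ge0$, so $\Delta Z\le\eta-\lr$. By \eqref{eq:hr} and $Z\ge0$,
\[
\ip{h_r(\cdot-y)}{\eta-\lr}\ge\ip{h_r(\cdot-y)}{\Delta Z}\ge-\kappa_rZ_y\ge-2d.
\]
With \eqref{eq:series} this gives $\ip{\pi(\cdot-y)}\eta\ge\rho_c+\alpha/2$ for large $L$. Now apply Proposition~\ref{p:fluid} and translation invariance.
\end{proof}

\subsection{An upper barrier}

The potential $Z$ is constrained from above only at the terminals. We show that it nevertheless lies essentially below
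\[
\uZ:=L\bigl(2\eps+\sfP(\lm-\um)\bigr).
\]
Near $x\in S^\circ$ we have $\uZ/L=2\eps(1-h_r(\cdot-x))+w_xh_r(\cdot-x)$, and elsewhere $\uZ/L=2\eps$. Define the truncated excess
\[
\psi:=\min\bigl\{1,(Z-\uZ)_+/L\bigr\}.
\]
It vanishes on $\sfT$ and on $\{Z=0\}$.

\begin{lemma}\label{l:upper}
We have $L^2\,\E_\Omega\|\nabla\psi\|^2\le CL^2\,\E_\Omega|\sfB|+CL\,\E_\Omega|\sfN|+o(LN^d)$.
\end{lemma}

\begin{proof}
By \eqref{eq:PR}, $-\Delta(Z-\uZ)=L\um+\ur-\eta^*+L\sfR(\lm-\um)$. Since $\psi$ is a non-decreasing $1$-Lipschitz function of $(Z-\uZ)/L$,
\[
L\|\nabla\psi\|^2\le L\ip\psi\um+\ip\psi{\ur-\eta^*}+L\|\nabla\psi\|\,\|\sfR(\lm-\um)\|_{-1}.
\]
The function $\um$ is bounded and supported on large sites, each of which is a terminal or is bad. Hence $\ip\psi\um\le C|\sfB|$.

Fix $K_0$ with $\sum_k\min\{k,K_0\}\nu(k)>\rho_c-\alpha$, and set $\hat\eta:=\min\{\eta,K_0\}$. Then $\eta^*\ge\hat\eta-K_0\one_\sfN$. For a fixed integer $\ell_0$, let $Y_x$ be the average of $\hat\eta$ over $x+B_{\ell_0}$. Moving this average onto $\psi$ gives
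\[
\ip\psi{\ur-\eta^*}\le K_0|\sfN|+\sum_x(\ur-Y_x)_++C\ell_0N^{d/2}\|\nabla\psi\|.
\]
By Young's inequality, with $C$ independent of $\ell_0$,
\[
L\|\nabla\psi\|^2\le C\Bigl(L|\sfB|+|\sfN|+\sum_x(\ur-Y_x)_++\frac{\ell_0^2N^d}L+L\|\sfR(\lm-\um)\|_{-1}^2\Bigr).
\]
The last two terms have expectation $o(N^d)$, by Lemma~\ref{l:reduction}. By \eqref{eq:local}, the upper limit of $\E(\ur-Y_0)_+$ as $L\to\infty$ is at most the mean of $(\rho_c-2\alpha-Y_0)_+$ under the product of $\nu$. This tends to $0$ as $\ell_0\to\infty$, by the law of large numbers.
\end{proof}

\subsection{The drift points inward}

We define the rescaled excess rate and its lower barrier by
\[
u:=L^\sigma\bigl(g(\eta)-1\bigr),\qquad\lu:=a-\dot\eps-\sfP\dot\lm.
\]
At occupied sites, $u_y=v(\eta_y/L)$. Near $x\in S^\circ$, the function $\lu$ is a convex combination of $a-\dot\eps$ and $\lu_x=\beta_x$. Elsewhere it equals $a-\dot\eps$.

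\begin{lemma}\label{l:drift}
If $\delta$ is small enough, then for large $L$,
\[
L\ip{\mu_+}{\lu-u}+L\ip{\mu_-}{u-\lu-\dot w}\le C\bigl(\Psi+L^2|\sfB|+L^2\|\nabla\psi\|^2\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Sites with $\mu_y<0$.} Such a site is a terminal, so $\eta_y/L\ge\delta/2$. The function $v$ is decreasing and is Lipschitz on $[\delta/2,\infty)$. By \eqref{eq:term} and \eqref{eq:inward},
\[
u_y\le v(\lm_y-2dw_y)+C|\mu_y|/L\le\lu_y+\dot w_y+C|\mu_y|/L.
\]
These sites contribute at most $C\|\mu\|^2\le C\Psi$.

\medskip
\emph{Exceptional sites with $\mu_y>0$.} If $\mu_y>0$, then $Z_y=\psi_y=0$. Also $\eta_y=\eta_y^*+\mu_y>0$, so $u_y=v(\eta_y/L)>0$. Fix $R$, depending only on $d$, with $\kappa_R\le1.05\,\kappa$. Call $y$ \emph{exceptional} if it is bad, or if $\psi\ge\eps(0)$ somewhere within distance $R$ of $y$. Since $\psi_y=0$, there are at most $|\sfB|+C\|\nabla\psi\|^2$ exceptional sites. Each contributes at most $CL\mu_y\le C(\mu_y^2+L^2)$.

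\medskip
\emph{The remaining sites with $\mu_y>0$.} Here $Z\le\uZ+L\eps$ within distance $R$ of $y$. We find a number $M_y\ge\delta$ such that
\begin{equation}\label{eq:My}
\eta^*_y\le LM_y\qquad\text{and}\qquad\lu_y\le v(M_y).
\end{equation}
This gives $u_y\ge v(M_y+\mu_y/L)\ge\lu_y-C\mu_y/L$, so these sites also contribute at most $C\Psi$. There are three cases.

(a) \emph{$y$ is a terminal.} At the other sites of $y+B_R$ we have $\Delta Z=\eta^*-\lr\ge-C$. Testing $\Delta Z$ with $h_R(\cdot-y)$, and using $Z_y=0$ and \eqref{eq:series}, gives
\[
\Delta Z_y\le\kappa_R\ip{\omega_R(\cdot-y)}Z+C\le L\bigl(3\kappa_R\eps+(\kappa_R-\kappa_r)w_y\bigr)+C\le\kappa L(3.15\,\eps+0.055\,z_y)+C.
\]
Adding $L\lm_y+\lr$, we get $\eta_y^*\le LM_y$ for large $L$, with $M_y:=X_y+\kappa(z_y/5+3\eps)$. The inequality $\lu_y\le v(M_y)$ is part of \eqref{eq:inward}.

In the other two cases we use $\eta^*_y=L\lm_y+\lr+\sum_{y'\sim y}Z_{y'}$.

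(b) \emph{$y$ is within distance $r$ of a small site $x\in S^\circ$.} By Proposition~\ref{p:barrier} and \eqref{eq:Polya},
\[
\eta_y^*/L\le(1+2d/\kappa)\lm_x+6d\eps+C/L\le3\delta.
\]
Also $\lu_y\le a_*+\frac12v(3\delta)\le v(3\delta)$, because $3\delta\le x_*$. We take $M_y:=3\delta$.

(c) \emph{Neither (a) nor (b) holds.} Then $y\notin S$, since $y$ is not bad. At the neighbours of $y$, the value of $\uZ/L$ is at most the larger of $2\eps$ and the maximum of $w$ over large labels. By part~1 of Proposition~\ref{p:barrier}, $\eta_y^*\le\delta L$. Moreover $\lu_y\le v(\delta)$, since $a\le v(\delta)$ and $\beta\le v(X)\le v(\delta)$ for large labels. We take $M_y:=\delta$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:stable}}

\textbf{Step 1. The initial value.}
Let $s(m):=\kappa\eps(0)\one\{m>\delta\}$, so that $\lm(0,m)=m-s(m)$. The function $L(\eps(0)-\sfP s)$ is non-negative and vanishes on $\sfT(0)$, so it is admissible in \eqref{eq:Psi}. Up to a constant, its residual is $(\eta(0)-Lm)+L\sfR s$. The first term has i.i.d.\ entries of bounded variance. Lemma~\ref{l:reduction} therefore gives
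\[
\E\mathcal V(0)\le CN^d+o(LN^d).
\]

\textbf{Step 2. Changes of the terminal set.}
When a terminal becomes small, a constraint disappears and $\Psi$ does not increase. Now suppose that a jump causes the terminal $x$ to be dropped. After the jump, but before its constraint is removed, \eqref{eq:term} gives $\mu_x\le-\frac25\delta L$. Once the constraint is removed we may take $h=|\mu_x|\one_x/(2d)$ in \eqref{eq:expand}. This lowers $\Psi$ by $\mu_x^2/(4d)\ge\delta^2L^2/(25d)$. So $\mathcal V$ does not increase when $\sfT$ changes.

Given the initial data, $(\eta,\sfD)$ is a time-inhomogeneous Markov chain on a finite set. Dynkin's formula yields
\begin{equation}\label{eq:Dynkin}
\E_\Omega\mathcal V(\tau)\le\E_\Omega\mathcal V(0)+\int_0^\tau\E_\Omega\bigl[\partial_\tau\Psi+L^{1+\sigma}\mathcal A\Psi\bigr],
\end{equation}
where both operators act with $\sfT$ held fixed.

\medskip
\textbf{Step 3. The Gronwall inequality.}
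By \eqref{eq:KKT} we have the dual formula
\[
\Psi=\max_{\mu'}\Bigl\{\ip{\mu'}{G(\eta-L\lm)}-\tfrac12\|\mu'\|_{-1}^2-L\ip{\mu'_-}w\Bigr\}.
\]
Here $\mu'$ ranges over the functions of mean zero that are non-negative off $\sfT$, and the unique maximizer is $\mu$. By the envelope theorem, for almost every $\tau$,
\[
\partial_\tau\Psi=-L\ip\mu{G\dot\lm}-L\ip{\mu_-}{\dot w}.
\]
By \eqref{eq:PR}, $G\dot\lm$ equals $G\sfR\dot\lm-\lu$ up to a constant. Lemmas~\ref{l:noise} and~\ref{l:drift} now give
\begin{align*}
\partial_\tau\Psi+L^{1+\sigma}\mathcal A\Psi
&\le L\ip{\mu_+}{\lu-u}+L\ip{\mu_-}{u-\lu-\dot w}-L\ip\mu{G\sfR\dot\lm}+CL^{1+\sigma}|\sfN|\\
&\le C\bigl(\Psi+L^2|\sfB|+L^2\|\nabla\psi\|^2+L^2\|\sfR\dot\lm\|_{-1}^2+L^{1+\sigma}|\sfN|\bigr).
\end{align*}
We insert this in \eqref{eq:Dynkin}, and use Lemmas~\ref{l:upper} and~\ref{l:reduction}, \eqref{eq:noniso} and \eqref{eq:N}. The result is
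\[
\E_\Omega\mathcal V(\tau)\le C\int_0^\tau\E_\Omega\mathcal V(\tau')\dd\tau'+o(LN^d).
\]
Gronwall's lemma completes the proof.\qed

\subsection{Proof of Theorem~\ref{t:main}}

Every site of $S$ is small, bad, or a terminal. On $\Omega$, \eqref{eq:term} and Cauchy--Schwarz therefore give
\[
\sum_x(LX_x-\eta_x^\tau)_+\le\delta L|S|+CL|\sfB|+(8d\,|S|\,\Psi)^{1/2}.
\]
Off $\Omega$ the sum is at most $CL|S|$, which has second moment $O(N^{2d})$. Proposition~\ref{p:stable}, \eqref{eq:noniso} and translation invariance yield $\E(LX_0-\eta_0^\tau)_+\le\delta+o(1)$. Since $\delta$ is arbitrary,
\begin{equation}\label{eq:onesided}
\E(LX_0-\eta_0^\tau)_+=o(1).
\end{equation}

Conservation of mass supplies the other direction. We have $\E\eta_0^\tau=\rho_c+M+O(1/L)$ and $\E[LX_0]=M$, so that
\[
\E[\eta_0^\tau-LX_0;\,m_0>0]+\E[\eta_0^\tau;\,m_0=0]=\rho_c+o(1).
\]
The first term is at least $-o(1)$ by \eqref{eq:onesided}. By \eqref{eq:local}, the law of $\eta_0^\tau$ given $m_0=0$ tends to $\nu$, so the second term is at least $\rho_c-o(1)$. Hence the first term tends to $0$ and the second to $\rho_c$. Together with \eqref{eq:onesided} and $\PP(m_0>0)=1/L$, the first limit proves part~1. The second proves part~2, by Scheff\'e's lemma.

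Now let $N=\infty$. Since $g$ is bounded, the graphical construction couples the processes on $\Z^d$ and on the torus. For fixed $L$, they agree at the origin up to time $TL^{1+\sigma}$ with probability tending to $1$ as the torus grows. Our bounds are uniform in $N$, so they pass to $\Z^d$ by Fatou's lemma.

For the last assertion we condition on $m_0$. Part~1 handles $m_0>0$. On $m_0=0$ we use $L|\phi(k/L)|\le Ck\one\{k\ge cL\}$ and part~2.

Finally, part~1 holds for every solution of \eqref{eq:LSW}. Any two solutions therefore have the same characteristics for $f_0$-almost every $m$. Some of these survive until time $T$, so the two mean fields agree almost everywhere.\qed

\appendix
\section{Proofs for the LSW equation}\label{app}

\subsection{Existence: Proof of Proposition~\ref{p:exist}}\label{app:exist}

For a given bounded $a\ge0$, set $n(\tau):=\int f_\tau$ and $q(\tau):=\int vf_\tau$. We split the second integral at $n^{1/(1+\sigma)}$ and use Lemma~\ref{l:char}. This gives $q\le C_1n^{1-\gamma}$, where $C_1:=b(C_0+1)$ and $\gamma:=\sigma/(1+\sigma)$. Let $Y$ solve $\dot Y=\kappa C_1(Y/M)^\gamma$ with $Y(0)=m_*$, and set
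\[
n_1:=\frac M{2Y(T)},\qquad a_*:=C_1n_1^{-\gamma}.
\]
The map $a\mapsto q/\max\{n,n_1\}$ sends the set $\{0\le a\le a_*\}\subset L^2(0,T)$ to itself. This set is convex, and is compact and metrizable in the weak topology.

The map is weakly continuous. Indeed, if $a_k\rightharpoonup a$, then the primitives converge uniformly, so $X_k(\tau,m)\to X(\tau,m)$ as long as $X(\tau,m)>0$. The convergence persists after extinction, because characteristics decrease below $x_*$. The bound $f_\tau\le C_0m^\sigma$ controls the contribution of small sizes, so $n_k\to n$ and $q_k\to q$ pointwise. The same bound shows that $n$ is continuous in $\tau$.

By the Schauder--Tychonoff theorem there is a fixed point $a$. We have $n(0)=1>n_1$. As long as $n\ge n_1$,
\[
\frac{\mathrm d}{\mathrm d\tau}\int Xf_0\dd m=\kappa(an-q)=0.
\]
All sizes are at most $\tilde Y:=m_*+\kappa\int_0^\tau a$, so $M\le n\tilde Y$ and $a\le C_1(\tilde Y/M)^\gamma$. By comparison $\tilde Y\le Y$, and hence $n\ge2n_1$. Thus $n$ never reaches $n_1$, and $(a,X)$ is a solution on $[0,T]$.\qed

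\subsection{Barriers: Proof of Proposition~\ref{p:barrier}}\label{app:barrier}

\textbf{Choice of $\lambda$.}
The mass is conserved and the sizes are bounded, so $n_*:=\inf_{\tau\le T}\int f_\tau>0$. While $X>0$,
\[
z(\tau)=30\kappa\int_0^\tau|v'(X(s))|\,J(s,\tau)^2\,\eps(s)\dd s.
\]
Since $\partial_sJ^2=-2\kappa|v'(X)|J^2$, the bound \eqref{eq:J} gives
\begin{equation}\label{eq:z}
z\le15\,\eps\,J(0,\tau)^2\le C\eps X^{-2\sigma},
\end{equation}
with $C$ independent of $\lambda$ and $\delta$. Let $x_0\le x_*$. If $X(\tau)\ge x_0$, then $X\ge x_0$ on $[0,\tau]$, and so $z\le C(x_0)\eps/\lambda$. With $f_\tau\le C_0m^\sigma$ we obtain
\begin{equation}\label{eq:zmean}
\int_{\{X>0\}}zf_0\dd m\le\eps\bigl(Cx_0^{1-\sigma}+C(x_0)/\lambda\bigr)\le\frac{n_*\eps}4,
\end{equation}
by choosing first $x_0$ and then $\lambda$. These choices do not depend on $\delta$.

\medskip
\textbf{Part 1.}
The bounds on $\eps$ and $z$ follow from the definition of $\eps$ and from \eqref{eq:z}. Both quantities are $o(\delta)$ as $\delta\to0$, which gives the remaining claims.

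\medskip
\textbf{Part 2.}
The large labels have $f_0$-measure at least $n_*-C\delta^{1+\sigma}\ge3n_*/4$. By \eqref{eq:zmean}, the integrals of $(X-\lm)f_0$ and of $(\um-X)f_0$ over the large labels are both at least $\kappa n_*\eps/2$.

Over the small labels, the integral of $Xf_0$ is at most $C\delta^{2+\sigma}$. The same holds for $\lm f_0$, for the following reason. A small label with $\lm(\tau)>0$ became small no earlier than $\tau':=(\tau-C\delta^{1+\sigma})_+$. Above $\delta$, characteristics decrease at speed at most $\kappa v(\delta)$, so $0<X(\tau')\le C\delta$. By Lemma~\ref{l:char} such labels have measure at most $C\delta^{1+\sigma}$.

Since $\sigma<1$, we have $\delta^{2+\sigma}=o(\eps(0))$ as $\delta\to0$. Part~2 therefore holds with $\alpha:=\kappa n_*\eps(0)/8$.

\medskip
\textbf{Part 3.}
By \eqref{eq:Polya} and part~1,
\[
0\le X-(\lm-2dw)=\kappa\eps+\tfrac1{10}(22d-\kappa)z\le\kappa(\eps+1.6\,z)\le\frac\delta{10}.
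\]
This is the first inequality in \eqref{eq:inward}. On $[0.9X,X]$ we have $|v'|\le1.25\,|v'(X)|$. Therefore
\[
v(\lm-2dw)\le v(X)+\kappa|v'(X)|(2z+1.25\,\eps)\le v(X)+\dot z=\beta+\dot w.
\]
Finally, convexity of $v$ gives
\[
v\bigl(X+\kappa(\tfrac15z+3\eps)\bigr)\ge v(X)-\kappa|v'(X)|(\tfrac15z+3\eps)=v(X)-\tfrac1{10}\dot z=\beta.
\]
This completes the proof.\qed

\end{document}
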